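\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\sQ}{{}^*\mathbb Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathbf H}
\newcommand{\DD}{\mathbf D}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dd}{d}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Freiman's $3k-4$ Theorem for sums of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite set $A$ of complex numbers determines at least about $|A|^2$ sums of boundedly many products. We describe the sets for which this number stays below $|A|^{3-\eps}$. If $1\in A$ and the sum of $m(\eps)$ copies of $AA$ has at most $|A|^{3-\eps}$ elements, then $\Q(A)$ is a number field of small discriminant, and $A$ is covered by few translates of a small Riemann--Roch set of this field. No additive structure, algebraicity, or bound on degrees or heights is assumed. The exponent $3$ is optimal, and so are the exponents in the bounds for the discriminant and the heights.
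\end{abstract}

\maketitle

\section{Introduction}

This article is about sets that grow slowly when their elements are multiplied in pairs and the products are added up. For a subset $A$ of a field, write
\[
AA=\{ab : a,b\in A\},\qquad m(AA)=AA+\cdots+AA\quad(m\text{ terms}).
\]
We ask what $A$ must look like when $m(AA)$ is small.

If $A$ is a finite-dimensional vector space $S$ over a subfield and $m$ is large, then $m(AA)$ is the linear span $S^2$ of the products. In this form the question has produced analogues of the addition theorems of Kneser \cite{HLX,BSZ18} and Vosper \cite{BSZ17}. An analogue of Freiman's $3k-4$ Theorem was conjectured in \cite{BCZ} and proved by Couvreur and Z\'emor \cite{CZ}; see \cite{TW} for later work. Let $K$ be a perfect field that is algebraically closed in $F=K(S)$, and suppose that $1\in S$, $\dim S=k$ and $\dim S^2=2k-1+\gamma$ with $\gamma\leq k-3$. Their theorem says that $F$ is the function field of a curve of genus $g\leq\gamma$, and that $S$ has codimension at most $\gamma-g$ in a Riemann--Roch space. When $K$ is finite, a dimension is the logarithm of a cardinality, so this describes the subspaces $A$ for which $|m(AA)|$ lies between $|A|^2$ and $|A|^3$.

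A field of characteristic zero has no non-trivial finite additive subgroup, and there the question belongs to sum-product theory. The exponent $2$ is again the least possible: for example, Balog showed that $|4(AA)|\geq |A|^2/2$ for sets of positive reals (see \cite{BRN}, and \cite{GK} for prime fields). We know of no inverse theorem for this inequality. The structure theorems for approximate rings \cite{Tao,KM} concern exponents close to $1$. We prove here that the statement of Couvreur and Z\'emor has a counterpart for \emph{arbitrary} finite sets in characteristic zero, in the whole range of exponents below $3$, with number fields in the place of curves.

The \emph{genus} of a number field $F$ of discriminant $\Delta_F$ is $g=\frac12\log|\Delta_F|$. The \emph{Riemann--Roch set} $\LL(D)$ of an Arakelov divisor $D$ consists of the elements of a fractional ideal that lie in a given box of $F\otimes\mathbb R$; definitions are recalled in Section~\ref{sec:nf}. We write $h$ for the absolute logarithmic Weil height.

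\begin{theorem}\label{thm:main}
For every $0<\eps<1$ there is an integer $m$ with the following property. Let $A$ be a finite subset of a field of characteristic zero, with $1\in A$ and $|A|\geq2$, and put $k=\log|A|$. If
\[
\log|m(AA)|=2k+\gamma\quad\text{with}\quad \gamma\leq(1-\eps)k,
\]
then $F=\Q(A)$ is a number field of degree $n\leq\eps k$ and genus $g\leq\gamma+\eps k$, and $n\,h(a)\leq k+\gamma+\eps k$ for all $a\in A$. Moreover, $A$ is covered by at most $|A|^\eps$ translates of a Riemann--Roch set $\LL(D)$ of $F$ such that
\[
\deg D\leq k+\gamma+\eps k\quad\text{and}\quad \log|\LL(D)|-k\leq\gamma-g+\eps k .
\]
\end{theorem}

The condition $1\in A$ is only a normalisation. The statement appears to be new already for integers, where it reads as follows.

\begin{corollary}
Let $m=m(\eps)$ and let $A\subset\Z$ be finite with $|m(AA)|\leq|A|^{3-\eps}$. Then $A$ is covered by at most $|A|^\eps$ translates of an arithmetic progression with at most $|m(AA)|/|A|^{1-\eps}$ terms.
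\end{corollary}

The recent counterexamples to the sum-product conjecture \cite{BSSZ} use boxes in number fields of degree about $\log|A|$ and bounded root discriminant. Theorem~\ref{thm:main} is uniform in the degree, and it shows that such fields are the only source of sets of that additive rank with few sums of products.

\begin{corollary}
In Theorem~\ref{thm:main}, suppose that $A$ spans a $\Q$-vector space of dimension at least $c\log|A|$. Then the root discriminant $|\Delta_F|^{1/n}$ is at most $e^{2/c}$.
\end{corollary}

Indeed $g\leq k$ and $n\geq ck$. The following examples show in what sense the theorem is sharp.

\begin{itemize}
\item If $A=\{1,\dots,N\}\cup\{x\}$ with $x$ transcendental, then $|m(AA)|=O_m(|A|^3)$. So the threshold $3$ cannot be raised.
\item If $A=\LL(D)$ with $D$ effective of degree greater than $2g$, then Lemma~\ref{lem:RR} gives $k=\deg D-g+O(n)$ and $\gamma\leq g+O(n\log 2m)$. So the bound on the genus is attained up to the error term.
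\item If $A=\{1,\dots,N\}\cup\{M\}$ for an integer $M>N$, then $k+\gamma\leq\log M+O_m(1)$. So the bound on heights is attained as well.
\item If $A=\{1,\dots,N\}\cup\{1/j: j\leq\log^2N\}$, then $|m(AA)|\leq N^{2+o(1)}$, but no progression of length $N^{O(1)}$ contains $A$. So covering cannot be replaced by inclusion.
\end{itemize}

We use an ultraproduct, and obtain no explicit value of $m(\eps)$. The plan of the proof comes from \cite{CZ}, which in turn builds on the argument of Lev and Smeliansky \cite{LS}. Since there is no field of constants, each step has to be replaced by a different one, as we now explain.

\section{Overview}

\subsection{The function field case}
In \cite{CZ} one picks $x\in S$ with as many poles as possible, so that $S+xS$ is almost a direct sum. Extending scalars from $K$ to $K(x)$ then hardly changes the dimension of $S$, while that of $S^2$ drops by at least $k$. The doubling constant falls below $2$, and Kneser's Theorem produces a field between $K(x)$ and $F$. Once this field is shown to be $F$, the equality $[F:K(x)]=\deg (x)_\infty$ bounds the degree of the divisor, and Clifford's Theorem bounds the genus.

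\subsection{The arithmetic setting}
In an ultraproduct, the $\Q$-span $S$ of $A$ has a real-valued dimension $\delta(S)$, obtained by counting its elements on a logarithmic scale. As a dimension over $\Q(y)$ we use the growth rate $\delta_y(S)$ of the dimensions of $S+yS+\dots+y^{t-1}S$. Both functions satisfy the usual formula for sums and intersections, and we prove a form of Kneser's Theorem for them. For $y\in S$ of large modulus it gives a $\Q(y)$-algebra $E$ with $0<\delta_y(E)<\infty$.

The main difficulty is to replace the equality $[F:K(x)]=\deg(x)_\infty$. We must show that $E$ comes from a number field of small degree, and that $\delta_y(E)$ bounds the height of $y$. The algebra $E$ contains spaces $U$ whose powers grow almost linearly. For such a space we find an integer $N$ such that the powers of $U$ are essentially given by expansions in base $N$ with digits in $U$. This bounds heights by about $\log N$. An entropy argument, based on the theorem of Gowers, Green, Manners and Tao \cite{GGMT}, then places a large part of a power of $U$ in a rational subspace of dimension about $\delta(U)k/\log N$. This subspace turns out to be close to a number field. In the product of the degree and the height, $\log N$ cancels.

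\subsection{Organisation of the article}
Section~\ref{sec:setup} introduces the dimensions $\delta$ and $\delta_y$, and Section~\ref{sec:kneser} proves Kneser's Theorem for them. Section~\ref{sec:linear} deals with spaces of linear growth; only Corollary~\ref{cor:E} is needed from it afterwards. Section~\ref{sec:end} proves Theorem~\ref{thm:main} for sets of algebraic numbers, and Section~\ref{sec:transc} deduces the general case.

\section{Setting up the proof of Theorem~\ref{thm:main}: the dimensions $\delta$ and $\delta_y$}\label{sec:setup}

\subsection{Background and notation}
We use Ruzsa's triangle inequality and covering lemma freely, see \cite{TV}. The latter says that a finite set $Z$ is covered by at most $|Z+X|/|X|$ translates of $X-X$.

\subsubsection{The arithmetic of number fields}\label{sec:nf}
Let $F$ be a number field of degree $n$ and genus $g$. For a place $v$, let $n_v$ be the local degree and let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\Q$. A \emph{divisor} is a finitely supported family $D=(D_v)$ of real numbers, with $D_v\in\log|F^\times|_v$ at the finite places. It is \emph{effective} if every $D_v$ is non-negative. We put
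\[
\deg D=\sum_v n_vD_v,\qquad \LL(D)=\{x\in F:|x|_v\leq e^{D_v}\text{ for all }v\},\qquad \ell(D)=\log|\LL(D)|.
\]
Multiplying $\LL(D)$ by an element of $F^\times$ gives the Riemann--Roch set of a divisor of the same degree. The divisor equal to $c$ at the infinite places and to $0$ elsewhere is written $[c]$. The divisor $K_F$ vanishes at infinity and its finite part defines the inverse different; it has degree $2g$. A tuple $\xi=(\xi_1,\dots,\xi_M)$ has a \emph{pole divisor} $D(\xi)_v=\log^+\max_i|\xi_i|_v$, of degree $n\,h(1:\xi_1:\dots:\xi_M)$.

The following is the Riemann--Roch Theorem of \cite{GS}, restated for boxes.

\begin{lemma}\label{lem:RR}
With absolute implied constants:
\begin{enumerate}
\item $\LL(D)=\{0\}$ if $\deg D<0$;
\item $\ell(D+[c])\leq\ell(D)+nc+O(n)$ for $c\geq0$;
\item $\ell(D)=\deg D-g+\ell(K_F-D)+O(n)$.
\end{enumerate}
In particular $\ell(D)\leq\deg D+O(n)$ if $\deg D\geq0$, and $\ell(K_F)\leq g+O(n)$.
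\end{lemma}

\begin{proof}
The first claim is the product formula. The finite part of $D$ defines a fractional ideal. It is a lattice of covolume $e^{g-\deg D}$ for the norm $\|x\|^2=\sum_{v\mid\infty}n_v|x|_v^2e^{-2D_v}$, and its dual is isometric to the lattice of $K_F-D$. In orthonormal coordinates adapted to the places, the difference of two lattice points of a unit cube lies in $\LL(D)$. So a unit cube contains at most $|\LL(D)|$ lattice points. This gives (2), and shows that the sum of $e^{-\pi\|x\|^2}$ over the lattice is $e^{\ell(D)+O(n)}$. Poisson summation now gives (3).
\end{proof}

The next lemma finds a linear combination with almost all the poles of a tuple.

\begin{lemma}\label{lem:comb}
Let $z,\xi_1,\dots,\xi_M\in\Qb$ and let $q\geq2$ be an integer. There are $c_i\in\{1,\dots,q\}$ such that
\[
h\Big(z+\sum c_i\xi_i\Big)\geq(1-1/q)\,h(1:\xi_1:\dots:\xi_M)-\log(2\,q!).
\]
\end{lemma}

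\begin{proof}
Choose the $c_i$ at random and call the sum $y$. Let $\lambda_v=|q!|_v$ for finite $v$ and $\lambda_v=1/2$ for infinite $v$. Fix $v$, and an index $i$ for which $|\xi_i|_v$ is largest. Whatever the other coefficients, at most one value of $c_i$ gives $|y|_v<\lambda_v|\xi_i|_v$. Hence $\EE\log^+|y|_v\geq(1-1/q)\log^+|\xi_i|_v+\log\lambda_v$. Sum over $v$ with the weights $n_v/n$.
\end{proof}

\subsubsection{Spaces and their products}
Fix a non-principal ultrafilter on the positive integers, and let $\sQ\subset\Omega$ be the ultrapowers of $\Q\subset\Qb$. We embed $\Qb$ in $\mathbb C$, so that elements of $\Omega$ have a modulus. An ultraproduct of sets, subspaces or number fields is called \emph{internal}, and an ultraproduct of finite sets is called \emph{hyperfinite}. Statements about ordinary objects transfer to internal ones. We shall often use \emph{saturation}: an internal set covered by countably many internal sets is covered by finitely many of them. Constants, exponents and numbers of summands are standard unless we say otherwise, and $\Q$ always means the standard rationals.

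Fix an infinite hyperreal $k>0$. For a non-empty hyperfinite set $X$, put
\[
\delta(X)=\st\big(\log|X|/k\big)\in[0,\infty],
\]
where $\st$ is the standard part. This is the coarse dimension of \cite{Hru}.

A \emph{space} is a $\Q$-subspace $U$ of $\Omega$ that is a countable union of hyperfinite sets. Its \emph{dimension} $\delta(U)$ is the supremum of $\delta(X)$ over hyperfinite $X\subset U$. The $\Q$-span of a hyperfinite set is a space. If $U$ and $V$ are spaces, then so are $U+V$, $U\cap V$, and the span of the products, which we write $UV$. We have $\delta(cU)=\delta(U)$ for $c\neq0$, and by saturation $\delta$ is continuous along increasing sequences of spaces. Moreover
\begin{equation}\label{eq:mod}
\delta(U+V)+\delta(U\cap V)=\delta(U)+\delta(V).
\end{equation}
Indeed, for hyperfinite $X\subset U$, $Y\subset V$ and $Z\subset U\cap V$ we have
\[
|X||Y|\leq|X+Y|\,|(X-X)\cap(Y-Y)|\quad\text{and}\quad|X+Y||Z|\leq|X+Z||Y-Z|.
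\]
If $U'\subset U$ and $\delta(U)<\infty$, we call $\delta(U)-\delta(U')$ the \emph{codimension} of $U'$. By \eqref{eq:mod}, the codimension of $U'+V'$ in $U+V$ is at most the sum of those of $U'$ in $U$ and of $V'$ in $V$.

\begin{lemma}\label{lem:fill}
Let $\delta(U)>u>0$, $\delta(W)>w>0$ and $M\geq u/w$. There are $c_1,\dots,c_M\in U$ with $\delta(c_1W+\dots+c_MW)\geq u$.
\end{lemma}

\begin{proof}
Take hyperfinite $X\subset U$ and $Y\subset W$ with $\delta(X)\geq u$ and $\delta(Y)\geq w$, and choose the $c_i$ at random in $X$. Two distinct points of $Y^M$ have the same image under $(y_i)\mapsto\sum c_iy_i$ with probability at most $1/|X|$. By Cauchy--Schwarz, some choice gives an image of size at least $\frac12\min(|X|,|Y|^M)$.
\end{proof}

\subsection{The space $S$}\label{sec:S}
Until Section~\ref{sec:transc} we only consider sets of algebraic numbers. Suppose that Theorem~\ref{thm:main} fails for such sets, for some $\eps$. For each $m$ pick a counterexample $A_m\subset\Qb$. Since $|m(A_mA_m)|>m$, the size of $A_m$ tends to infinity. Let $A$, $F$, $n$, $g$, $k$ and $\gamma$ denote the ultraproducts of the corresponding objects, and use this $k$ to define $\delta$. To reach a contradiction it is enough to prove the conclusions of the theorem for these internal objects.

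Let $S$ be the $\Q$-span of $A$ and put $\gamma_0=\st(\gamma/k)$. We claim that
\begin{equation}\label{eq:hyp}
\delta(S)\geq1\quad\text{and}\quad\delta(S^2)\leq2+\gamma_0\leq3-\eps .
\end{equation}
Let $P_l=l(AA)$. The numbers $\delta(P_l)$ increase to a limit $\lambda\leq2+\gamma_0$. The numbers $\delta(P_l-P_l)$ also increase, and $|P_l-P_l|\leq|P_{2l}|^2/|P_l|$ shows that they are at most $\lambda$. After multiplication by a positive integer, a hyperfinite subset of $S^2$ lies in finitely many translates of some $P_l-P_l$. This proves \eqref{eq:hyp}.

\subsection{Tame rings}
A subring of $\Omega$ that is also a space is called \emph{tame} if each of its hyperfinite subsets spans a space of finite dimension. The next lemma shows that $\Q[S]$ is tame. It adapts Petridis's proof of Pl\"unnecke's inequality \cite{Pet}; see \cite{Lec} for vector spaces.

\begin{lemma}
We have $\delta(S^t)<\infty$ for every $t$.
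\end{lemma}

\begin{proof}
Let $\lambda\geq 1$ be the infimum of $\delta(VS)/\delta(V)$ over spaces $V\subset S$ of positive dimension, and put $f(V)=\delta(VS)-\lambda\delta(V)$. Then $f\geq0$, so \eqref{eq:mod} gives $f(V+V')\leq f(V)+f(V')$. Choose non-zero $V_i\subset S$ with $f(V_i)\leq2^{-i}$ and let $W_j=\sum_{i\geq j}V_i$. Then $f(W_j)\leq2^{1-j}$, and $\delta(W_j)$ decreases to a limit $\mu\geq\delta(S)/\lambda>0$.

For a finite set $C\subset\Omega$ write $CW=\sum_{c\in C}cW$. For $W\subset S$ we have
\[
\delta(CWS)\leq\lambda\,\delta(CW)+|C|f(W).
\]
Indeed, add an element $c\neq0$ to $C$ and put $W'=W\cap c^{-1}CW$. Then $\delta(CW)$ grows by $\delta(W)-\delta(W')$, while $\delta(CWS)$ grows by at most $\delta(WS)-\delta(W'S)\leq\lambda(\delta(W)-\delta(W'))+f(W)$.

So the function $\varphi(C)=\lim_j\delta(CW_j)$ satisfies $\varphi(CC')\leq\lambda\varphi(C)$ for finite $C'\subset S$. Hence $\varphi(C)\leq\lambda^t\mu$ for finite $C\subset S^t$, and therefore
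\[
\delta(CW_j)\leq\lambda^t\mu+|C|\,(\delta(W_j)-\mu).
\]
Suppose that $\delta(S^t)>\lambda^t\mu+1$. Then Lemma~\ref{lem:fill} gives, for each $j$, a set $C\subset S^t$ of size bounded independently of $j$ with $\delta(CW_j)\geq\lambda^t\mu+1$. This is impossible for large $j$.
\end{proof}

If $R$ is tame and $\mathbb K\subset\Omega$ is a countable field, then $\mathbb KR$ is tame, by saturation. \emph{From here to the end of Section~\ref{sec:linear}, we fix an arbitrary tame ring $R$, and every space is assumed to lie in some $\mathbb KR$.} This class of spaces is closed under sums, intersections, products and multiplication by elements of $\Omega$.

\subsection{Dimension over $\Q(y)$}
Let $y\in\Omega^\times$. For a set or a space $U$ write
\[
U[y]_t=U+yU+\dots+y^{t-1}U .
\]
Let $U$ be a space of finite dimension. Applying \eqref{eq:mod} to $U[y]_t$ and $yU[y]_t$ shows that $\delta(U[y]_t)$ is concave in $t$. We may therefore define
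\begin{equation}\label{eq:defdy}
\delta_y(U)=\lim_{t\to\infty}\frac{\delta(U[y]_t)}t=\inf_t\frac{\delta(U[y]_t)}t\leq\delta(U+yU)-\delta(U).
\end{equation}
For a general space, $\delta_y(U)$ is the supremum over its subspaces of finite dimension. Passing to a subspace of codimension $\eta$ lowers $\delta_y$ by at most $\eta$, so $\delta_y$ too is continuous along increasing sequences. Since $\Q(y)U$ is an increasing union of spaces $f(y)^{-1}U[y]_t$ with $f$ a polynomial, we get $\delta_y(\Q(y)U)=\delta_y(U)$.

The function $\delta_y$ is an algebraic entropy, and the first part of the next lemma is an addition theorem of the kind studied in \cite{SV}.

\begin{lemma}\label{lem:dim}
Let $(\Bbbk,\dim)$ be $(\Q,\delta)$ or $(\Q(y),\delta_y)$. The following hold for spaces that are vector spaces over $\Bbbk$.
\begin{enumerate}
\item $\dim(U+V)+\dim(U\cap V)=\dim U+\dim V$.
\item For all $u_0,w,\eta>0$ there is an integer $M$ such that, whenever $0<u\leq u_0$, $\dim U>u$ and $\dim W>w$, there are $c_1,\dots,c_M\in U$ with $\dim\sum c_iW\geq u-\eta$.
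\end{enumerate}
\end{lemma}

\begin{proof}
Only the case of $\delta_y$ is new. We first show that if $\delta(Z)<\infty$ and $W\subset Z[y]_t$ is any space, then
\begin{equation}\label{eq:star}
\delta_y(W)\geq\frac{\delta(W)}t-\Big(\frac{\delta(Z[y]_t)}t-\delta_y(Z)\Big).
\end{equation}
The space $\sum_{i<r}y^{it}W$ lies in $W[y]_{rt}$ and has codimension at most $r(\delta(Z[y]_t)-\delta(W))$ in $Z[y]_{rt}$. Dividing by $rt$ and letting $r\to\infty$ gives \eqref{eq:star}. Note that the bracket does not depend on $W$ and tends to $0$ as $t\to\infty$.

(1) By continuity we may assume $U=\Q(y)U_0$ and $V=\Q(y)V_0$ with $U_0,V_0$ of finite dimension. Put $I_t=U_0[y]_t\cap V_0[y]_t$. By \eqref{eq:mod}, $\delta(I_t)/t$ tends to $\delta_y(U)+\delta_y(V)-\delta_y(U+V)$. By \eqref{eq:star} this limit is at most $\delta_y(U\cap V)$. Conversely, if $W\subset U\cap V$ is spanned by a hyperfinite set, then $f(y)W\subset I_s$ for some $s$ and some polynomial with $f(y)\neq0$. Hence $f(y)W[y]_t\subset I_{s+t}$, and the limit is at least $\delta_y(W)$.

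(2) Take $U_0\subset U$ and $W_0\subset W$, spanned by hyperfinite sets, with $\delta_y(U_0)>u$ and $\delta_y(W_0)>w$. Choose integers $b>u_0/\eta$ and $M\geq bu_0/w$. For each $t$, Lemma~\ref{lem:fill} gives $c_1,\dots,c_M\in U_0[y]_{bt}$ with $\delta(\sum c_iW_0[y]_t)\geq btu$. This sum lies in $Z[y]_{(b+1)t}$, where $Z=U_0W_0$ has finite dimension by tameness. For large $t$, \eqref{eq:star} gives $\delta_y(\sum c_iW)\geq bu/(b+1)-o(1)\geq u-\eta$.
\end{proof}

\section{Kneser's Theorem for $\delta$ and $\delta_y$}\label{sec:kneser}

Let $(\Bbbk,\dim)$ be as in Lemma~\ref{lem:dim}. We use the Dyson transform, as in \cite{HLX}. Dimensions are real numbers, so repeated transforms need not terminate, and we work with an almost extremal pair.

\begin{proposition}\label{prop:kneser}
Let $U,V$ be non-zero spaces over $\Bbbk$ with $\dim UV<\dim U+\dim V$, and put $\sigma=\dim U+\dim V-\dim UV$. For every $\eta>0$ there is a space $E$, which is a $\Bbbk$-algebra, such that
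\[
\sigma\leq\dim E\leq\dim EU\leq\dim UV+\eta .
\]
\end{proposition}

\begin{proof}
We may assume $\eta<\sigma/2$. Call a pair of spaces $(U',V')$ over $\Bbbk$ \emph{admissible} if
\[
U\subset U',\quad 0\neq V'\subset V,\quad U'V'\subset UV,\quad \dim U'+\dim V'=\dim U+\dim V.
\]
Then $\dim U'\leq\dim UV$, and hence $\dim V'\geq\sigma$. If $cV'\cap U'\neq0$, the pair $(U'+cV',\,V'\cap c^{-1}U')$ is again admissible, by Lemma~\ref{lem:dim}(1).

Let $M$ be given by Lemma~\ref{lem:dim}(2) for the parameters $\dim UV+\eta$, $\sigma/2$ and $\eta/2$, and let $\tau=\eta/(3M)$. Choose an admissible pair for which $\dim U'$ is within $\tau$ of its supremum, and set
\[
\mathcal E=\{c\in\Omega:\dim(U'+cV')\leq\dim U'+\tau\}.
\]
By this choice, $\mathcal E$ contains every $c$ with $cV'\cap U'\neq0$. In particular it contains $b^{-1}U'$ for every non-zero $b\in V'$. We establish three properties of $\mathcal E$.

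\emph{It is a vector space over $\Bbbk$.} For $c\in\mathcal E$, the space $\{b\in V':cb\in U'\}$ has codimension at most $\tau$ in $V'$. Two such spaces have a non-zero common element, so $\mathcal E$ is closed under addition. It is clearly closed under scalars.

\emph{Every space $W\subset\mathcal E$ over $\Bbbk$ has $\dim W\leq\dim U'+\eta$.} Otherwise there would be $c_1,\dots,c_M\in W$ with $\dim\sum c_iV'\geq\dim U'+\eta/2$, whereas $\dim(U'+\sum c_iV')\leq\dim U'+M\tau$.

\emph{It is stable under multiplication by $\xi=b'/b$, for all non-zero $b,b'\in V'$.} The second property, applied to $b^{-1}U'+b'^{-1}U'$, gives $\dim(U'+\xi U')\leq\dim U'+\eta$. For non-zero $c\in\mathcal E$ it follows that
\[
\dim(U'+\xi cV')\leq\dim U'+\eta+\tau<\dim U'+\dim V' .
\]
So $\xi cV'\cap U'\neq0$, and $\xi c\in\mathcal E$.

Now fix a non-zero $b\in V'$ and let $E=\Bbbk[b^{-1}V']$. Then $\dim E\geq\dim V'\geq\sigma$. Also $b^{-1}EU\subset\mathcal E$, so $\dim EU\leq\dim U'+\eta\leq\dim UV+\eta$.
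\end{proof}

For $\delta$ no such algebra exists, which gives a Cauchy--Davenport inequality.

\begin{corollary}\label{cor:CD}
For non-zero spaces $U,V$ we have $\delta(UV)\geq\delta(U)+\delta(V)$.
\end{corollary}

\begin{proof}
Otherwise there is a ring $E$ with $0<\delta(E)<\infty$. Take a hyperfinite $X\subset E$ with $2\delta(X)>\delta(E)$. Let $a$ and $b$ be non-zero elements of $X-X$ of largest and smallest modulus. The map $(x,x')\mapsto bx+2ax'$ is injective on $X\times X$ and takes values in $E$, a contradiction.
\end{proof}

\section{Spaces of linear growth}\label{sec:linear}

By Corollary~\ref{cor:CD} we always have $\delta(U^T)\geq T\delta(U)$. In this section we show that near equality forces $U$ to be arithmetic.

\begin{proposition}\label{prop:linear}
For every $\eps'>0$ there are an integer $T$ and a real $\eta>0$ with the following property. Let $U$ be a space with $1\in U$, $0<\delta(U)<\infty$ and $\delta(U^T)\leq(T+\eta)\delta(U)$. Then $U$ lies in an internal number field of degree $n'=o(k)$, and
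\[
n'\,h(\xi)\leq(1+\eps')\,\delta(U)\,k\quad\text{for all }\xi\in U.
\]
\end{proposition}

We shall use it in the following form, where $\deg y$ is the degree of $y$ over $\sQ$.

\begin{corollary}\label{cor:E}
Let the space $E$ be a $\Q(y)$-algebra with $0<\delta_y(E)<\infty$. Then every hyperfinite subset of $E$ lies in an internal number field of degree $o(k)$, and $(\deg y)\,h(y)\leq(\delta_y(E)+o(1))k$.
\end{corollary}

\begin{proof}
Fix $\eps'$, with its $T$ and $\eta$. Enlarge the given hyperfinite set so that its span $Z\subset E$ contains $1$ and $(T+\eta)\delta_y(Z)>T\delta_y(E)$. For $U=Z[y]_t$ we have $U^T\subset Z^T[y]_{Tt}$, so $\delta(U^T)\leq Tt\,\delta_y(E)+o(t)$ as $t\to\infty$. Hence the proposition applies for large $t$. With $\xi=y^{t-1}$ it gives $(t-1)(\deg y)h(y)\leq(1+\eps')\delta(Z[y]_t)k$. Let $t\to\infty$ and then $\eps'\to0$.
\end{proof}

\subsection{Three lemmas on ordinary sets}
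No ultraproduct appears in this subsection.

\subsubsection{Finding a lattice}
Random variables take finitely many values. We write $\HH$ for Shannon entropy, and $\dd[X;Y]=\HH(X-Y)-\frac12\HH(X)-\frac12\HH(Y)$ for the Ruzsa distance, computed with independent copies. It is non-negative and satisfies the triangle inequality. If $U_G$ is uniform on a finite subgroup $G$, the definition gives
\begin{equation}\label{eq:UG}
\log|G|\leq\HH(X)+2\dd[X;U_G],\qquad \HH(X\bmod G)\leq2\dd[X;U_G].
\end{equation}
We need two further facts.
\begin{itemize}
\item The fibring inequality \cite[Prop.~1.4]{GMT}: for a homomorphism $\pi$, the distance $\dd[X;Y]$ is at least $\dd[\pi X;\pi Y]$ plus the average distance between the conditioned variables $(X\mid\pi X=u)$ and $(Y\mid\pi Y=v)$.
\item The entropic form of Marton's conjecture \cite[Thm.~1.3]{GGMT}: if $X,Y$ take values in an $\mathbb F_p$-vector space, there is a finite subgroup $G$ such that $\dd[X;U_G]$ and $\dd[Y;U_G]$ are at most $C_p\dd[X;Y]$, where $C_p$ depends only on $p$.
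\end{itemize}
The first half of the next proof follows the reduction modulo a prime of \cite{GMT}. The second half gains a factor $j$ from the dilations.

\begin{lemma}\label{lem:lattice}
For a prime $p$ and $0<\theta<1$ there is $C=C(p,\theta)\geq1$ with the following property. Let $X,X'$ be independent and identically distributed in a $\Q$-vector space, let $j\geq1$, and suppose that $\HH(X-p^iX')\leq\HH(X)+K$ for $0\leq i\leq j$. Then the group generated by the support of $X$ has a subgroup $\Gamma$, of some rank $r$, such that $\HH(X\bmod\Gamma)\leq CK$ and
\[
(1-\theta)\,r\log p\leq\HH(X\bmod p\Gamma\mid X\bmod\Gamma)\leq(1+\theta)K/j .
\]
\end{lemma}

\begin{proof}
All groups below are subgroups of the group $\Lambda$ generated by the support. Write $\HH(\Gamma)=\HH(X\bmod\Gamma)$ and $e(\Gamma)=\HH(p\Gamma)-\HH(\Gamma)$. For a coset $u$ of $\Gamma$, let $X_u$ be $X$ conditioned to lie in $u$. Put $\DD(\Gamma)=\EE_{u,v}\dd[X_u;X_v]$, where $u,v$ are independent copies of $X\bmod\Gamma$, and
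\[
\Psi(\Gamma)=\HH(\Gamma)+C_1\DD(\Gamma),\qquad C_1=4(C_p+1)/\theta .
\]
We have $\Psi(\Lambda)\leq C_1K$. By the fibring inequality, $\DD$ does not increase on passing to a subgroup. Call $\Gamma$ \emph{stable} if it minimises $\Psi$ among its subgroups and is generated by those differences of points of the support that it contains. Since $\Psi$ depends only on the induced partition of the support, every $\Gamma$ contains a stable $\Gamma^*$ with $\Psi(\Gamma^*)\leq\Psi(\Gamma)$.

\emph{The lower bound holds for every stable $\Gamma$.} Let $p\Gamma\subset\Gamma'\subset\Gamma$. After a translation, each $X_u$ gives a variable $\bar X_u$ in $\Gamma/\Gamma'$. Put $s=\HH(\Gamma')-\HH(\Gamma)=\EE_u\HH(\bar X_u)$. Stability and the fibring inequality give
\[
\EE_{u,v}\dd[\bar X_u;\bar X_v]\leq\DD(\Gamma)-\DD(\Gamma')\leq s/C_1 .
\]
Choose $v$ with $\EE_u\dd[\bar X_u;\bar X_v]\leq s/C_1$. By \cite{GGMT} there is a subgroup $G=\Gamma''/\Gamma'$ with $\dd[\bar X_v;U_G]\leq C_ps/C_1$, and so $\EE_u\dd[\bar X_u;U_G]\leq\theta s/4$. By \eqref{eq:UG},
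\[
\log[\Gamma'':\Gamma']\leq(1+\theta/2)s,\qquad \HH(\Gamma'')-\HH(\Gamma)\leq\theta s/2 .
\]
Iterate this, starting from $\Gamma'=p\Gamma$. The groups increase and $s$ decreases geometrically, so we reach a group with $s=0$. That group contains all the differences that generate $\Gamma$, so it equals $\Gamma$. Adding up, $r\log p\leq e(\Gamma)(1+\theta/2)/(1-\theta/2)$, as required.

\emph{Choosing $\Gamma$.} For any finite chain with $\Gamma_{a+1}\subset p\Gamma_a$, and for $0\leq i\leq j$, we claim that
\begin{equation}\label{eq:chain}
\sum_a\big(e(\Gamma_a)-e(p^i\Gamma_a)\big)\leq K .
\end{equation}
Extend $\Gamma_0\supset p\Gamma_0\supset\Gamma_1\supset\cdots$ to a filtration running from the whole vector space to $0$. The entropy of a variable is the sum of its conditional entropies along the steps. At each step, the conditional entropy of $X-p^{-i}X'$ is at least that of $X$ and at least that of $p^{-i}X'$, as one sees by conditioning on the other summand. Use the first bound at the steps $\Gamma_a\supset p\Gamma_a$ and the second elsewhere. This shows that the left side of \eqref{eq:chain} is at most $\HH(X-p^{-i}X')-\HH(X)\leq K$.

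Apply \eqref{eq:chain} with $i=j$ to a long chain $\Gamma_a=p^a\Gamma$. Since $e(p^a\Gamma)=0$ for large $a$, we get $\sum_{i<j}e(p^i\Gamma)\leq K$ for every $\Gamma$. Averaging \eqref{eq:chain} over $i<j$ now gives $\sum_a(e(\Gamma_a)-K/j)\leq K$ for every chain.

Take $\Gamma_0=\Lambda^*$ and $\Gamma_{a+1}=(p\Gamma_a)^*$. These groups are eventually zero, so there is a first $b$ with $e(\Gamma_b)\leq(1+\theta)K/j$. For $a<b$ we have $e(\Gamma_a)-K/j\geq\theta e(\Gamma_a)/2$, whence $\sum_{a<b}e(\Gamma_a)\leq2K/\theta$. Finally $\Psi(\Gamma_{a+1})\leq\Psi(\Gamma_a)+e(\Gamma_a)$, so $\HH(\Gamma_b)\leq(C_1+2/\theta)K$. The group $\Gamma_b$ has all the required properties.
\end{proof}

\subsubsection{Counting points of bounded height in a subspace}
The next bound does not depend on the degree of the field that the subspace generates. The proof is Dudley's random sampling argument \cite{Dud}.

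\begin{lemma}\label{lem:count}
There is an absolute constant $C_0$ such that, for $B\geq1$, a $\Q$-subspace $V\subset\Qb$ of dimension $d$ has at most $e^{C_0dB}$ elements of height at most $B$.
\end{lemma}

\begin{proof}
Consider $e^L$ such elements, where we may assume $L\geq d\geq1$. Put $\rho=e^{24B}$ and let $\sigma$ be a random complex embedding of $\Q(V)$. For two distinct elements $\xi,\xi'$ we have $h(1/(\xi-\xi'))\leq3B$. By Markov's inequality, with probability at least $3/4$ we have both $|\sigma\xi|\leq\rho$ and $|\sigma\xi-\sigma\xi'|\geq1/\rho$. In that case $\sigma\xi$ and $\sigma\xi'$ are separated by one of the half-planes $\operatorname{Re}z\geq l/(2\rho)$ or $\operatorname{Im}z\geq l/(2\rho)$, with $l\in\Z$ and $|l|\leq2\rho^2+1$.

By the union bound, some choice of $\lceil2L\rceil$ embeddings separates all pairs. So our elements are distinguished by $J=O(L\rho^2)$ half-spaces of $V\otimes\mathbb R$, and these define at most $(eJ/d)^d$ regions. Hence $L/d\leq\log(L/d)+48B+O(1)$, and $L=O(dB)$.
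\end{proof}

\subsubsection{Recognising a number field}
We use two results. The first is the bound of Cohen and Moshkovitz for the slice rank in terms of the geometric rank \cite[Thm.~1]{CM}. Let $f:V\times V'\to V''$ be a bilinear map of finite-dimensional $\Q$-vector spaces whose zero set has codimension $c$ as a variety. Then there are subspaces $V_1\subset V$, $V_2\subset V'$ and $V_3\subset V''$ with $f(V_1\times V_2)\subset V_3$ and $\operatorname{codim}V_1+\operatorname{codim}V_2+\dim V_3\leq3c$.

The second is Kneser's Theorem for field extensions \cite{HLX}. For non-zero finite-dimensional $V_1,V_2\subset\Qb$, the stabiliser $F'=\{x:xV_1V_2\subset V_1V_2\}$ is a number field, and $\dim V_1V_2\geq\dim V_1+\dim V_2-[F':\Q]$.

\begin{lemma}\label{lem:field}
Let $0<\theta\leq1/100$ and let $p\geq2^{1/\theta}$ be prime. Let $V,W\subset\Qb$ be $\Q$-subspaces of dimension $d\geq1$, and let $\Gamma\subset V\times V$ be a finitely generated group of rank $r\geq2(1-2\theta)d$. Suppose that, in some coset of $\Gamma$ in $V\times V$, the pairs $(\xi,\xi')$ with $\xi\xi'\in W$ meet at least $p^{(1-\theta)r}$ cosets of $p\Gamma$. Then a number field of degree at most $(1+24\theta)d$ contains every $\xi$ such that $\dim(V\cap\xi V)\geq(1-2\theta)d$.
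\end{lemma}

\begin{proof}
Let $w$ be the dimension of the zero set of the bilinear map $V\times V\to(V^2+W)/W$. Identify the given coset with $\Z^r$. The pairs in question lie on a subvariety of affine $r$-space of dimension at most $w$, defined by equations of degree at most $2$. By B\'ezout's inequality \cite[Ex.~12.3.1]{Ful}, its components have total degree at most $2^r$. The closure of each $\Q$-component over $\Z$ is flat, so reduction modulo $p$ increases neither its dimension nor its degree. The reductions therefore have at most $2^rp^w$ points over $\mathbb F_p$ in total. Hence $w\geq(1-2\theta)r$, and the zero set has codimension $2d-w\leq8\theta d$.

By \cite{CM} there are $V_1,V_2\subset V$ with
\[
(d-\dim V_1)+(d-\dim V_2)+\dim\big((V_1V_2+W)/W\big)\leq24\theta d .
\]
So $\dim V_1V_2\leq(1+24\theta)d$, and the stabiliser $F'$ of $V_1V_2$ has degree at least $(1-24\theta)d$. Thus $V_1V_2$ has dimension $1$ over $F'$. It follows that $[F':\Q]\leq(1+24\theta)d$, and that $F'$ contains all quotients of elements of $V_1$. For $\xi$ as in the statement, $\dim(V_1\cap\xi V_1)\geq(1-50\theta)d>0$, so $\xi$ is such a quotient.
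\end{proof}

\subsection{The integer $N$ and the heights}
We now prove Proposition~\ref{prop:linear}. The constants are chosen in the following order. Let $\theta\leq1/100$ be small in terms of $\eps'$, let $p\geq2^{1/\theta}$ be prime, and let $C=C(p,\theta)$. Put
\[
C_2=6C+7,\qquad\alpha_i=(2C+1)\,C_2^{\,i}.
\]
Choose an integer $I$ with $2(1-\theta)^I<1/(4C_0)$, and an integer $a\geq\max(2\alpha_I,5/\theta)$. Let $T=2a+1$, and choose $\eta\leq\theta$ with $(3\cdot2^T+T)\eta\leq1/10$.

Replacing $k$ by $\delta(U)k$, we may assume that $\delta(U)=1$. Corollary~\ref{cor:CD} then gives
\begin{equation}\label{eq:lin}
l\leq\delta(U^l)\leq l+\eta\qquad(l\leq T).
\end{equation}

\subsubsection{Expansions in base $N$}
Take a hyperfinite $X\subset U$ with $\delta(X)\geq1-\eta$, and put $Y=X-X$. Following an idea from \cite{BKT,GK}, we look at the first number that leaves a set of quotients. Let $N=p^j$ be the least power of $p$, with internal exponent $j\geq 0$, that is not a quotient of two elements of $Y$. Then $j\geq1$, and every $p^i$ with $0\leq i\leq j$ is a quotient of two elements of $Y\cup pY$. Write $N=u/w$ with $u,w\in U$.

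By the choice of $N$ we have $|X+NX|=|X|^2$. So $\delta(U+NU)\geq2-2\eta$, and in particular $N$ is infinite. Corollary~\ref{cor:CD} gives
\[
\delta(U^l+NU^l)=\delta\big(U^{l-1}(U+NU)\big)\geq l+1-2\eta .
\]
Hence, for $l<T$, the subspace $w(U^l+NU^l)$ of $U^{l+1}$ has codimension at most $3\eta$. If $c_l$ denotes the codimension of $w^{l-1}U[N]_l$ in $U^l$, then $c_1=0$ and $c_{l+1}\leq2c_l+3\eta$, so $c_l\leq3\cdot2^l\eta$. By the covering lemma, every hyperfinite subset of $U$ is covered by $e^{(\eta+o(1))k}$ translates of $Y$, so $\delta(Y[N]_l)\geq\delta(U[N]_l)-l\eta$. Therefore
\begin{equation}\label{eq:digits}
\delta(U[N]_l)\geq\delta(Y[N]_l)\geq\delta(U^l)-1/10\qquad(l\leq T).
\end{equation}

\begin{lemma}\label{lem:height}
For $1\leq s\leq a$ and $\xi\in U^s$ we have $h(\xi)\leq(s+5)\log N$. In particular $h(\xi)\leq(1+\theta)\log N$ for $\xi\in U$.
\end{lemma}

\begin{proof}
Let $Z=Y[N]_{s+1}$. Then $w^s(Z+\xi Z)\subset U^{2s+1}$, so $\delta(Z+\xi Z)<2\delta(Z)$ by \eqref{eq:lin} and \eqref{eq:digits}. Hence $\xi$ is a quotient of two elements of $Z-Z$, that is, of two polynomials in $N$ of degree at most $s$ with coefficients in $Y-Y$. Let $B$ be the maximum of $h(1:\xi_1:\dots:\xi_{2a+2})$ over all $\xi_i\in Y-Y$. We obtain
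\[
h(\xi)\leq B+s\log N+\log(s+1).
\]
By Lemma~\ref{lem:comb} with $q=2$, some $\xi_0\in U$ has $h(\xi_0)\geq B/2-\log4$. Taking $\xi=\xi_0^4$ and $s=4$ gives $B\leq4\log N+O(1)$. Since $N$ is infinite, the first claim follows. For the second, apply it to $\xi^a$.
\end{proof}

\subsection{The number field}
Call an internal $\sQ$-subspace $V\subset\Omega$ of hyperfinite dimension \emph{$\alpha$-large} if $\delta(U^a\cap V)\geq\delta(U^a)-\alpha$. Let $\rho(\alpha)$ be the infimum of $\st(\dim V\cdot\log N/k)$ over $\alpha$-large $V$, where $\dim$ is now the dimension over $\sQ$. The function $\rho$ is non-increasing.

\begin{lemma}\label{lem:rho}
We have $\rho(\alpha_0)\leq1+6\theta$ and $\rho(\alpha_I)\geq1/(4C_0)$.
\end{lemma}

\begin{proof}
Take a hyperfinite $Z\subset U^a$ with $\delta(Z)\geq\delta(U^a)-\eta$. For $0\leq i\leq j$, a dilate of $Z-p^iZ$ lies in $(Y\cup pY)Z-(Y\cup pY)Z$, which is a hyperfinite subset of $U^{a+1}$ independent of $i$. By \eqref{eq:lin}, Lemma~\ref{lem:lattice} applies to the uniform distribution on $Z$ with $K=(1+3\eta)k$. Some coset of the resulting group $\Gamma$ contains a proportion at least $e^{-CK}$ of $Z$, so the $\sQ$-span of $\Gamma$ is $\alpha_0$-large. Its dimension $r$ satisfies $(1-\theta)r\log N\leq(1+\theta)K$. This gives the first bound.

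If $V$ is $\alpha_I$-large, then $\delta(U^a\cap V)\geq a/2$. The elements of $U^a$ have height at most $2a\log N$ by Lemma~\ref{lem:height}, so Lemma~\ref{lem:count} gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By Lemma~\ref{lem:rho} and the choice of $I$, there is $i<I$ with $\rho(\alpha_{i+1})\geq(1-\theta)\rho(\alpha_i)$. Put $\alpha=\alpha_i$, and choose an $\alpha$-large $V$ of dimension $d\leq(1+\theta)\rho(\alpha)k/\log N$. Then
\begin{equation}\label{eq:minimal}
\text{every $C_2\alpha$-large subspace has dimension at least }(1-2\theta)d .
\end{equation}
We shall apply Lemma~\ref{lem:field} to $V$ and $W=w^aV$.

\emph{Many products fall in $W$.} Let $U'=U^a\cap V$. Since $N\in\sQ$, the space $w^a(U'+N^aU')$ lies in $U^{2a}\cap W$. The space $U^a+N^aU^a$ contains $w^{a-1}U[N]_{2a}$. So \eqref{eq:digits} shows that $U^{2a}\cap W$ has codimension at most $2\alpha+1$ in $U^{2a}$.

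Take a hyperfinite $Z\subset U'$ with $\delta(Z)\geq\delta(U')-1$. The products of two elements of $Z$ lie in at most $e^{(2\alpha+1+o(1))k}$ cosets of $W$. Applying the pigeonhole principle for each $\xi$, we see that
\[
P=\{(\xi,\xi')\in Z\times(Z-Z):\xi\xi'\in W\}
\]
satisfies $\delta(P)\geq2\delta(U')-2\alpha-3$.

\emph{The lattice.} Both $P-P$ and $P-pP$ lie in $U'\times U'$. So Lemma~\ref{lem:lattice} applies to the uniform distribution on $P$, with $j=1$ and $K=(2\alpha+4)k$. It gives a group $\Gamma\subset V\times V$ of rank $r$. By the lower bound on the conditional entropy, $P$ meets at least $p^{(1-\theta)r}$ cosets of $p\Gamma$ inside some coset of $\Gamma$. Also, some coset of $\Gamma$ contains a subset $P'\subset P$ with
\[
\delta(P')\geq\delta(P)-C(2\alpha+4)\geq2\delta(U^a)-C_2\alpha .
\]
The image of $P'$ under the first projection, and its largest fibre, both have $\delta$ at least $\delta(U^a)-C_2\alpha$. Taking differences, we see that the image and the kernel of this projection on the $\sQ$-span of $\Gamma$ are both $C_2\alpha$-large. By \eqref{eq:minimal}, $r\geq2(1-2\theta)d$.

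\emph{Conclusion.} Lemma~\ref{lem:field} now gives an internal number field $F'$ of degree
\[
n'\leq(1+24\theta)d\leq(1+O(\theta))\,k/\log N=o(k).
\]
Let $\xi\in U$ be non-zero. Both $U'$ and $\xi U'$ lie in $U^{a+1}$, so by \eqref{eq:mod} and \eqref{eq:lin},
\[
\delta(U'\cap\xi U')\geq2\delta(U')-\delta(U^{a+1})\geq\delta(U^a)-2\alpha-2 .
\]
Hence $V\cap\xi V$ is $C_2\alpha$-large, and $\xi\in F'$ by \eqref{eq:minimal} and Lemma~\ref{lem:field}. Finally, Lemma~\ref{lem:height} gives $n'h(\xi)\leq(1+O(\theta))k$, with an absolute implied constant.
\end{proof}

\section{From Proposition~\ref{prop:linear} to a proof of Theorem~\ref{thm:main}}\label{sec:end}

\subsection{Choosing the element $y$}
We return to the setting of Section~\ref{sec:S}. Put $\eta=\eps/10$ and $\beta=\delta(S^2)-\delta(S)$. By \eqref{eq:hyp},
\begin{equation}\label{eq:beta}
\beta\leq1+\gamma_0\quad\text{and}\quad\beta\leq2\delta(S)-\eps .
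\end{equation}
Take a hyperfinite $X\subset S$ with $\delta(X)\geq\delta(S)-\eta$. Divide $A$, $S$ and $X$ by a non-zero element of $X-X$ of least modulus. We still have $1\in S\subset F$, and $A$ still generates $F$ as an internal field. The rescaling preserves \eqref{eq:hyp} and takes Riemann--Roch sets to Riemann--Roch sets of the same degree.

Call $y\in S$ \emph{dominant} if $|y|\geq1+\max\{|x|:x\in X-X\}$. Every element of $S$ is a difference of two dominant elements. If $y$ is dominant, a non-zero polynomial with coefficients in $X-X$ cannot vanish at $y$, because its leading term is larger than all the others together. Thus
\begin{equation}\label{eq:direct}
|X'[y]_t|=|X'|^t\quad\text{for every internal $X'\subset X$ and every internal }t\geq1 .
\end{equation}
In particular $\delta_y(S)\geq\delta(S)-\eta$. On the other hand $yS\subset S^2\cap yS^2$, so \eqref{eq:mod} and \eqref{eq:defdy} give $\delta_y(S^2)\leq\beta$. By \eqref{eq:beta} we have $\delta_y(S^2)<2\delta_y(S)$. Proposition~\ref{prop:kneser}, applied to $U=V=\Q(y)S$, yields a $\Q(y)$-algebra $E$ with
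\begin{equation}\label{eq:E}
0<\delta_y(E)\leq\delta_y(ES)\leq\beta+\eta .
\end{equation}
By Corollary~\ref{cor:E}, every dominant $y$ satisfies
\begin{equation}\label{eq:dominant}
\deg y=o(k)\quad\text{and}\quad(\deg y)\,h(y)\leq(\beta+\eta+o(1))k .
\end{equation}

\subsection{The degree of $F$ and the heights}

\begin{lemma}\label{lem:primitive}
For every $z\in S$, the element $z+x$ generates $F$ over $\sQ$ for all but an infinitesimal proportion of $x\in X$.
\end{lemma}

\begin{proof}
We first bound $n$ crudely. Take a dominant $y$, and $E$ as in \eqref{eq:E}. If $s_1,\dots,s_\kappa\in S$ are linearly independent over $E$, then $\kappa\,\delta_y(E)\leq\delta_y(ES)$. So there is a finite maximal such family, and every $a\in A$ satisfies a relation $c_0a=\sum c_is_i$ with $c_i\in E$ and $c_0\neq0$. By saturation, all the coefficients can be taken in one hyperfinite subset of $E$. By Corollary~\ref{cor:E}, they lie in a number field of degree $o(k)$. Each $s_i$ has degree at most $k^2$ by \eqref{eq:dominant}. Hence $n\leq k^{2\kappa+1}$.

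A number field of degree $n$ has at most $n^{\log_2n}$ subfields. Indeed, every intermediate group in the Galois correspondence is generated by the bottom group and at most $\log_2n$ of its $n$ cosets. So $F$ has $e^{o(k)}$ internal subfields.

Let $F_1$ be a proper one, put $S_1=S\cap F_1$, and take $a\in A\setminus F_1$. The sum $S_1^2+aS_1\subset S^2$ is direct, so $3\delta(S_1)\leq\delta(S^2)\leq3\delta(S)-\eps$ by Corollary~\ref{cor:CD}. The number of $x\in X$ with $z+x\in F_1$ is at most
\[
|(X-X)\cap F_1|\leq e^{(\delta(S)-\eps/3+o(1))k}.
\]
Since $\eta<\eps/3$, summing over $F_1$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:tuples}
We have $n=o(k)$, and every finite tuple $\xi$ of elements of $S$ satisfies $\deg D(\xi)\leq(\beta+\eta+o(1))k$.
\end{lemma}

\begin{proof}
Let $\xi=(\xi_1,\dots,\xi_M)$ and fix $q\geq2$. Choose $z\in S$ of such large modulus that $z+x+\sum c_i\xi_i$ is dominant for all $x\in X$ and all $c_i\in\{1,\dots,q\}$. A standard multiple of the largest element of $X\cup(X-X)\cup\{\xi_1,\dots,\xi_M\}$ will do. By Lemma~\ref{lem:primitive}, there is one $x$ for which all $q^M$ of these elements generate $F$. Then \eqref{eq:dominant} gives $n=o(k)$, and with Lemma~\ref{lem:comb} it gives
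\[
(1-1/q)\deg D(\xi)\leq(\beta+\eta+o(1))k+n\log(2\,q!).
\]
The last term is $o(k)$, and $q$ is arbitrary.
\end{proof}

The elements of the original set $A$ are quotients $\xi_1/\xi_2$ of elements of $S$, and $h(\xi_1/\xi_2)\leq h(1:\xi_1:\xi_2)$. With \eqref{eq:beta}, this proves the statements of Theorem~\ref{thm:main} on the degree and on the heights.

\subsection{The divisor $D$}
Choose a finite tuple $\xi$ in $S$ for which $\st(\deg D(\xi)/k)$ is within $\eta$ of its supremum. For $x\in X$, let $G_x$ be the effective divisor $D(\xi,x)-D(\xi)$, with its infinite components rounded up to integers. Then $\deg G_x\leq(\eta+o(1))k$.

The number of effective divisors of degree at most $t$ with integral infinite components is at most
\[
e^{2t}\sum_Ge^{-2\deg G}\leq e^{2t}\,\zeta_F(2)\,(1-e^{-2})^{-n}\leq e^{2t}\,4^n .
\]
So $G_x$ takes a constant value $G$ on an internal subset $X'\subset X$ with $\delta(X')\geq\delta(S)-3\eta$. Put $D=D(\xi)+G+[\log2]$. This divisor is effective, $\LL(D)$ contains both $X'$ and $X'-X'$, and Lemma~\ref{lem:tuples} gives
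\begin{equation}\label{eq:D}
\deg D\leq(\beta+\eta+o(1))k,\qquad\ell(D)\geq\log|X'|\geq(\delta(S)-3\eta-o(1))k .
\end{equation}
By the covering lemma, $A$ is covered by $|A+X'|/|X'|\leq e^{(3\eta+o(1))k}$ translates of $\LL(D)$.

\subsection{The genus}
By \eqref{eq:beta} and the choice of $\eta$,
\begin{equation}\label{eq:gap}
\beta+\eta<2(\delta(S)-3\eta).
\end{equation}

\begin{lemma}
We have $g=O(k)$.
\end{lemma}

\begin{proof}
Let $y$ be dominant. For internal $t\geq1$ put $D_t=D+(t-1)D(y)+[\log t]$, so that $X'[y]_t\subset\LL(D_t)$. Then $\deg D_t\leq t(\beta+\eta+o(1))k$, and $\deg D_t$ increases by $O(k)$ at each step. Suppose that $g/k$ is infinite, and let $t$ be least with $\deg D_t>2g$. Then $\deg D_t=(2+o(1))g$ and $\LL(K_F-D_t)=\{0\}$. By \eqref{eq:direct} and Lemma~\ref{lem:RR},
\[
t\log|X'|\leq\ell(D_t)=\deg D_t-g+O(n)=\big(\tfrac12+o(1)\big)\deg D_t .
\]
This contradicts \eqref{eq:D} and \eqref{eq:gap}.
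\end{proof}

The last step is the classical proof of Clifford's Theorem; see \cite{Gro} for an earlier arithmetic version of that theorem.

\begin{lemma}
We have $\LL(K_F-D)=\{0\}$.
\end{lemma}

\begin{proof}
Suppose that this set contains some $\omega\neq0$. Then $\omega^{-1}\LL(K_F-D)=\LL(D')$ for an effective divisor $D'$ of degree $O(k)$. Since $n=o(k)$, Lemma~\ref{lem:RR}(2) shows that the $\Q$-span of any $\LL(D_1)$ has dimension $\st(\ell(D_1)/k)$. In particular the $\Q$-algebra generated by $\LL(D+D')$ is tame.

This algebra contains the spans $U$ of $\LL(D)$ and $U'$ of $\LL(D')$, and $\omega UU'$ lies in the span of $\LL(K_F)$. Corollary~\ref{cor:CD} and Lemma~\ref{lem:RR} give
\[
\ell(D)+\ell(K_F-D)\leq g+o(k),\qquad\ell(D)-\ell(K_F-D)=\deg D-g+o(k).
\]
So $2\ell(D)\leq\deg D+o(k)$, which contradicts \eqref{eq:D} and \eqref{eq:gap}.
\end{proof}

Therefore $\ell(D)=\deg D-g+o(k)$. Combining this with \eqref{eq:D}, \eqref{eq:beta} and $\delta(S)\geq1$, we find
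\[
\deg D\leq k+\gamma+2\eta k,\qquad g\leq\gamma+5\eta k,\qquad\ell(D)-k\leq\gamma-g+2\eta k .
\]
All the conclusions of Theorem~\ref{thm:main} thus hold for $A$, and hence for some $A_m$. This is the contradiction we were seeking, and the theorem is proved for sets of algebraic numbers.

\section{When $A$ is not known to be algebraic}\label{sec:transc}

Let $m$ be the integer just obtained, and let $A$ be an ordinary finite set in any field of characteristic zero that satisfies the hypotheses of Theorem~\ref{thm:main}. It remains to show that every element of $A$ is algebraic, since $\Q(A)$ then embeds in $\Qb$.

Suppose that $a\in A$ is transcendental. Let $B$ be the $\Q$-algebra generated by $A$ and the inverses of the non-zero elements of $A-A$. It is a finitely generated domain containing the polynomial ring $\Q[a]$. By Chevalley's Theorem, all but finitely many homomorphisms $\Q[a]\to\Qb$ extend to $B$. So there is a homomorphism $\varphi:B\to\Qb$ for which $\varphi(a)$ has degree greater than $k$.

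The set $A'=\varphi(A)$ contains $1$, has the same size as $A$, and satisfies $|m(A'A')|\leq|m(AA)|$. By the algebraic case, $\Q(A')$ has degree at most $\eps k$. This contradiction completes the proof of Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{GGMT24}

\bibitem[BCZ18]{BCZ} C. Bachoc, A. Couvreur and G. Z\'emor, \emph{Towards a function field version of Freiman's Theorem}, Algebraic Combin. 1 (2018).

\bibitem[BSZ17]{BSZ17} C. Bachoc, O. Serra and G. Z\'emor, \emph{An analogue of Vosper's Theorem for extension fields}, Math. Proc. Cambridge Philos. Soc. 163 (2017).

\bibitem[BSZ18]{BSZ18} C. Bachoc, O. Serra and G. Z\'emor, \emph{Revisiting Kneser's Theorem for field extensions}, Combinatorica 38 (2018).

\bibitem[BRN15]{BRN} A. Balog and O. Roche-Newton, \emph{New sum-product estimates for real and complex numbers}, Discrete Comput. Geom. 53 (2015).

\bibitem[BSSZ26]{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

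\bibitem[BKT04]{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. 14 (2004).

\bibitem[CM22]{CM} A. Cohen and G. Moshkovitz, \emph{Structure vs.\ randomness for bilinear maps}, Discrete Anal. 2022:12.

\bibitem[CZ24]{CZ} A. Couvreur and G. Z\'emor, \emph{Freiman's $3k-4$ Theorem for function fields}, arXiv preprint, August 2024.

\bibitem[Dud78]{Dud} R. M. Dudley, \emph{Central limit theorems for empirical measures}, Ann. Probab. 6 (1978).

\bibitem[Ful98]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GS00]{GS} G. van der Geer and R. Schoof, \emph{Effectivity of Arakelov divisors and the theta divisor of a number field}, Selecta Math. 6 (2000).

\bibitem[GK07]{GK} A. A. Glibichuk and S. V. Konyagin, \emph{Additive properties of product sets in fields of prime order}, in Additive Combinatorics, CRM Proc. Lecture Notes 43, 2007.

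\bibitem[GGMT24]{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem[GMT23]{GMT} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, arXiv:2306.13403.

\bibitem[Gro01]{Gro} R. P. Groenewegen, \emph{The size function for number fields}, J. Th\'eor. Nombres Bordeaux 13 (2001).

\bibitem[HLX02]{HLX} X.-D. Hou, K. H. Leung and Q. Xiang, \emph{A generalization of an addition theorem of Kneser}, J. Number Theory 97 (2002).

\bibitem[Hru13]{Hru} E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013).

\bibitem[KM26]{KM} K. Krupi\'nski and S. Machado, \emph{On the structure of approximate rings}, arXiv:2604.04581.

\bibitem[Lec14]{Lec} C. Lecouvey, \emph{Pl\"unnecke and Kneser type theorems for dimension estimates}, Combinatorica 34 (2014).

\bibitem[LS95]{LS} V. F. Lev and P. Y. Smeliansky, \emph{On addition of two distinct sets of integers}, Acta Arith. 70 (1995).

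\bibitem[Pet12]{Pet} G. Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica 32 (2012).

\bibitem[SV15]{SV} L. Salce and S. Virili, \emph{The Addition Theorem for algebraic entropies induced by non-discrete length functions}, arXiv:1505.02354.

\bibitem[TW26]{TW} N. Tan{\i}sal{\i} and M. Wessel, \emph{High dimensional Riemann--Roch spaces in linear spaces with small squares}, arXiv:2609.06822.

\bibitem[Tao09]{Tao} T. Tao, \emph{The sum-product phenomenon in arbitrary rings}, Contrib. Discrete Math. 4 (2009).

\bibitem[TV06]{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
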